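\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newcommand{\BS}{\mathfrak S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\lam}{\lambda}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ev}{ev}

\title{Syzygies of classical invariants in odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20G05, 13D02 (primary), 20C30, 05E45 (secondary)}

\begin{document}

\begin{abstract}
For an orthogonal, symplectic or general linear group of degree $m$, the
annihilator of tensor space is known to be stable under base change in odd
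characteristic. We prove that its higher syzygies fail to be stable at every
prime $p>2m$. Thus, for each fixed rank, the Betti numbers of determinantal
ideals depend on the characteristic at all large primes. For the orthogonal
group of degree one, the syzygies are homology groups of the matching complex.
For every odd prime $p$ we determine exactly which homology groups of this
complex are nonzero modulo $p$, and we deduce that every odd prime occurs in
its torsion.
\end{abstract}

\maketitle

\section{Introduction}

Let $m$ be a positive integer, $K$ an infinite field of characteristic
different from $2$, and $U$ a $K$-vector space of dimension $m$. Let $G$ be one
of the groups $O(U)$, $Sp(U)$, $GL(U)$. By the work of De Concini and Procesi
\cite{DP}, of Dipper, Doty and Hu \cite{DDH}, and of Doty and Hu \cite{DH},
Schur--Weyl duality for $G$ has the following two properties.
\begin{enumerate}
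\item[(a)] The algebra $\End_G(U^{\otimes r})$ is a quotient of a Brauer
algebra, or of $K\BS_r$ when $G=GL(U)$.
\item[(b)] The kernel of this quotient map, the annihilator of tensor space,
is stable under base change.
\end{enumerate}
In other words, neither the generators of the tensor invariants nor the
relations between them depend on the characteristic. An explicit description
of the annihilator for $O(U)$ is given in \cite[Theorem 1.4]{DH}.

The subject of this paper is the continuation of (a) and (b): the relations
between the relations, and so on. We first fix the setting. Let $(x_{ij})$ be
an $N\times N$ matrix of indeterminates, taken symmetric, alternating or
generic according as $G$ is $O(U)$, $Sp(U)$ or $GL(U)$. Put $A=\Z[x_{ij}]$.
Let $I$ be the ideal generated by the minors of size $m+1$, or by the
Pfaffians of size $m+2$ in the symplectic case, and put $R=A/I$. By \cite{DP},
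$R$ is free over $\Z$, and $R_K$ is the ring of $G$-invariant functions of $N$
vectors (together with $N$ covectors if $G=GL(U)$). The variable $x_{ij}$
becomes the pairing $\langle i,j\rangle$ of the $i$th and $j$th arguments.

These rings are graded by the degrees in the separate arguments. For even
$n\le N$, the \emph{part of weight $n$} of a graded module will mean the
component which is multilinear in $n$ chosen arguments and does not involve
the others. For $GL(U)$, half of the chosen arguments are to be vectors. In
weight $2r$, the ring $A$ has a basis of Brauer diagrams (of permutations, for
$GL(U)$), and $I_K$ is the annihilator of $U^{\otimes r}$. For a commutative
ring $\Lambda$ we set
$$
T_d(n;\Lambda):=\text{the part of weight $n$ of }
\Tor_d^{A_\Lambda}(R_\Lambda,\Lambda).
$$
So $T_1$ records generators of the annihilators, $T_2$ the relations between
those generators, and so forth. In characteristic zero all these groups were
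computed by Lascoux \cite{La} and by J\'ozefiak, Pragacz and Weyman
\cite{JPW}. We need only the following consequence.

\begin{lem}[{\cite[Sections 6.1, 6.3, 6.4]{We}}]\label{rational}
If $T_d(n;\Q)\neq0$, then $n-2d\le m\sqrt{2n}$.
\end{lem}

Indeed, each term of those resolutions has a parameter $t\ge0$ for which
$n-2d=2tm$ and $n\ge2t^2$ in the generic case, while $n-2d=tm$ and $n\ge t^2$
in the other two cases.

A few small primes are known to behave differently. Hashimoto \cite{Has} found
extra syzygies of generic minors in characteristic $3$, Kurano \cite{Ku} of
Pfaffians in characteristic $2$, and Andersen \cite{An} of symmetric
$2\times2$ minors in characteristic $5$. Further primes up to $13$ are
discussed below. For fixed $m$ and $N$ only finitely many primes can be
exceptional, and one might hope for a bound on them in terms of $m$ alone. Our
first main result shows that there is no such bound.

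\begin{thm}\label{main1}
Let $G$ be any of the three groups, and let $p>2m$ be a prime.
\begin{enumerate}
\item[(a)] If $w\ge1$ and $n=2pw\le N$, then $T_d(n;\F_p)\ne0$ for some
$d\le w(p-1)$.
\item[(b)] If $N\ge2p(m^2p+1)$, then $\Tor^A(R,\Z)$ has an element of order
$p$, and some Betti number of $R$ is strictly larger over $\F_p$ than over
$\Q$.
\end{enumerate}
\end{thm}

Part (a) says that $n-2d$ can grow linearly in $n$ in characteristic $p$, in
contrast with Lemma \ref{rational}.

For $G=O_1$ we obtain an exact answer. A \emph{matching} on $\{1,\dots,n\}$
is a set of pairwise disjoint two-element subsets, called edges. The matchings
form a simplicial complex $M_n$. Let $M(n)$ be its augmented chain complex,
graded by the number of edges. Thus $M_d(n)$ is spanned by the products
$\sigma=e_1\wedge\dots\wedge e_d$ of disjoint edges, and $\partial$ is the
alternating sum of the deletions of one edge. We index homology by the number
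$s=n-2d$ of unmatched vertices:
$$
H(n,s;\Lambda):=H_{(n-s)/2}\bigl(M(n)\otimes\Lambda\bigr)
=\widetilde H_{(n-s)/2-1}(M_n;\Lambda).
$$
This group is taken to be zero unless $0\le s\le n$ and $s\equiv n\pmod2$. For
$G=O_1$ and even $n$ we have $T_d(n;\Lambda)=H(n,n-2d;\Lambda)$; see
\cite{RR}. The following facts are due to Bouc.

\begin{lem}[\cite{Bo}; see also \cite{SW}]\label{bouc}
1) The $\Q\BS_n$-module $H(n,s;\Q)$ is the direct sum of the Specht modules
$S^\lam_\Q$, where $\lam$ runs over the self-conjugate partitions of $n$ with
$s$ diagonal nodes. For $s\ge1$ and $n\equiv s\pmod 2$, it is therefore
nonzero if and only if $n\ge s^2$.

2) For $s\ge3$ we have $H(3s-2,s;\Z)\cong\Z/3\Z$.
\end{lem}

Bj\"orner, Lov\'asz, Vre\'cica and \v Zivaljevi\'c \cite{BLVZ} proved that
$H(n,s;\Z)=0$ for $n<3s-2$. The $3$-torsion was studied by Shareshian and
Wachs \cite{SW} and by Jonsson \cite{Jo1}. With the help of a computer,
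Jonsson \cite{Jo2} found elements of order $5,7,11,13$ in the homology of
$M_{14},M_{23},M_{47},M_{62}$ respectively, and in some further cases. Whether
this pattern continues for all odd primes was left open there. Put
$$
N_p(s):=\sum_{i=1}^s\min(2i-1,\,p)=
\begin{cases}
s^2,&\text{if }s\le(p+1)/2,\\
ps-(p^2-1)/4,&\text{if }s\ge(p-1)/2.
\end{cases}
$$
Our second main result is the following.

\begin{thm}\label{main2}
Let $p$ be an odd prime, let $s\ge1$, and let $n\equiv s\pmod2$.
\begin{enumerate}
\item[(a)] $H(n,s;\F_p)\ne0$ if and only if $n\ge N_p(s)$.
\item[(b)] Suppose that $s\ge(p+3)/2$. Then $H(n,s;\Z)$ has an element of
order $p$ if and only if $n\ge ps-(p^2-1)/4$.
\end{enumerate}
\end{thm}

Taking $s=(p+3)/2$ gives $p$-torsion in the homology of $M_n$ for
$n=(p+3)^2/4-2$. This formula produces the values $7,14,23,47,62$ met above.
The theorem also determines the odd prime divisors of the order of every
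finite group $H(n,s;\Z)$. We do not settle the case $p=2$, the primes
$p\le2m$ in Theorem \ref{main1}, or the existence of $p$-torsion in the
infinite groups with $s\le(p+1)/2$.

Sections 2 and 3 are devoted to Theorem \ref{main1}. In Section 2 we evaluate
the invariants of weight $2p$ on a space $V$ of dimension $(p+1)/2$ and
construct a resolution of length at most $p-1$. In Section 3 we make $V$ a
single Jordan block over $K[t]/(t^p)$, and work modulo free modules to show
that no tensor power of this resolution becomes null-homotopic in the Koszul
complex. The use of Jordan blocks modulo free modules is borrowed from the
theory of the Verlinde category \cite{GM,Os}. Section 4 contains an exact
sequence for the matching complex and the vanishing half of Theorem
\ref{main2}. Section 5 collects the facts about tilting modules which are
needed for the nonvanishing half, and that half is proved in Section 6.

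\section{A short resolution of the invariants of weight $2p$}

From now on $p=2h+1$ is an odd prime, $K$ is an algebraically closed field of
characteristic $p$, and $V$ is a $K$-vector space of dimension $h+1$. We write
$\nabla(\lam)$ for a dual Weyl module of a general linear group, and $S^\lam$
for the Specht module, which is its multilinear weight space. If all hook
lengths of $\lam$ are less than $p$, then $\lam$ is a $p$-core, so $S^\lam$ is
simple and projective.

In this section and the next we assume that $m\le h$. Let
$\Sigma=\BS_p\times\BS_p$. Let $R(2p)$ be the $K\Sigma$-module of
$G$-invariant multilinear forms in two blocks of $p$ arguments. For $GL(U)$,
the first block consists of vectors and the second of covectors.

\begin{lem}\label{specht}
The module $R(2p)$ has a filtration with factors $S^\lam\boxtimes S^\mu$,
where $\lam$ and $\mu$ are partitions of $p$ with at most $m$ rows.
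\end{lem}

\begin{proof}
Take the weight space $(1^p)$ in the Cauchy filtration of
$\Sym^p(U\otimes K^p)$ from \cite{ABW}. This gives a
$GL(U)\times\BS_p$-filtration of $U^{\otimes p}$ with factors
$\nabla(\lam)\otimes S^\lam$, where $\lam$ has at most $m$ rows. There is a
similar filtration for $U^*$. Now $R(2p)$ is the space of $G$-invariants in
the tensor product of two such modules.

A tensor product of two dual Weyl modules of $GL(U)$ has a good filtration
\cite[II.4.21]{Ja}. Since $p$ is odd, it still has one after restriction to
the identity component of $G$; see \cite{vdK}. That component has index at
most $2$, so these modules have no first cohomology over $G$. Hence taking
invariants is exact on the product filtration.
\end{proof}

For a $K\BS_p$-module $L$ put $L[V]=L\otimes_{K\BS_p}V^{\otimes p}$, and for a
$K\Sigma$-module $L$ put $L[V]=L\otimes_{K\Sigma}V^{\otimes2p}$. These are
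$GL(V)$-modules.

\begin{lem}\label{hook}
Let $\lam$ be a partition of $p$ with at most $h$ rows. Then $S^\lam$ has a
projective resolution $P^\lam$ with the following properties.
\begin{enumerate}
\item[(1)] $P^\lam_i[V]=0$ for $h<i<2h$.
\item[(2)] The subcomplex of $P^\lam[V]$ formed by the terms of degree at most
$h$ has homology only in degree zero.
\end{enumerate}
\end{lem}

\begin{proof}
If $\lam$ is not a hook, then $S^\lam$ is projective and there is nothing to
prove. Suppose that $\lam$ is the hook with $c$ rows, where $1\le c\le h$.

Let $L^i$ be the $i$th exterior power of the permutation module $K^p$. It is
induced from the module $\sgn\boxtimes K$ of $\BS_i\times\BS_{p-i}$. Thus
$L^i$ is projective for $1\le i\le p-1$, and
$$
L^i[V]=\textstyle\bigwedge^iV\otimes\Sym^{p-i}V,
$$
which vanishes for $i>h+1$. The modules $L^i$ form two exact complexes. The
first is the Koszul complex, given by contraction with the sum of the
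coordinates. The second is given by multiplication by the sum of the basis
vectors. The module $S^\lam$ is the cokernel of the Koszul map
$L^{c+1}\to L^c$. Splicing the two complexes at $L^p$, we obtain a projective
resolution which begins
$$
S^\lam\leftarrow L^c\leftarrow L^{c+1}\leftarrow\cdots\leftarrow L^{p-1}
\leftarrow L^{p-1}\leftarrow L^{p-2}\leftarrow\cdots\leftarrow L^1 .
$$
Its term of degree $i$ is $L^{c+i}$ for $i\le p-1-c$, and is $L^{2p-1-c-i}$
for $p-c\le i\le2p-2-c$. If $h<i<2h$, then both $c+i$ and $2p-1-c-i$ are at
least $h+2$. This proves (1).

The terms of degree at most $h$ all belong to the first run. On $V$ they give
the part of the exact Koszul complex of $V$ in exterior degrees
$c,\dots,c+h$. Since $\bigwedge^{c+h+1}V=0$, this proves (2).
\end{proof}

\begin{prop}\label{short}
There are a projective resolution $P$ of the $K\Sigma$-module $R(2p)$, and a
$GL(V)$-subcomplex $Z$ of $P[V]$ concentrated in degrees $0,\dots,p-1$, such
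that the augmentation $Z\to R(2p)[V]$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Apply the horseshoe lemma to the filtration in Lemma \ref{specht} and the
resolutions $P^\lam\boxtimes P^\mu$. We get a resolution $P$ with a degreewise
split filtration whose factors are these resolutions. As a graded module,
$P[V]$ is a direct sum of terms $P_i^\lam[V]\otimes P_j^\mu[V]$. Let $Z$ be the
sum of those with $i\le h$ and $j\le h$. It lies in degrees at most $2h=p-1$.

By Lemma \ref{hook}(1), every other nonzero term has degree at least $p-1$. So
$Z$ coincides with $P[V]$ in degrees at most $p-2$. It follows that $Z$ is a
subcomplex, and that $H_0(Z)=H_0(P[V])=R(2p)[V]$. Finally, $Z$ is filtered by
tensor products of the complexes in Lemma \ref{hook}(2), so it has no homology
in positive degrees.
\end{proof}

\section{Proof of Theorem \ref{main1}}

Let $\Gamma=K[t]/(t^p)$, regarded as a Hopf algebra with $t$ primitive, and
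let $\varepsilon:\Gamma\to K$ be its counit. The tensor product of a free
$\Gamma$-module with any $\Gamma$-module is free. We take
$$
V=\Gamma/(t^{h+1}),
$$
and let $v:V\to K$ be the map induced by $\varepsilon$. Through the action of
$t\in\mathfrak{gl}(V)$, the complexes of Section 2 become complexes of
$\Gamma$-modules. The dimension of $V$ was chosen to make the next lemma true.

\begin{lem}\label{null}
There is a $\Gamma$-homomorphism $\phi:V\otimes V\to\Gamma$, invariant under
the interchange of the two factors, such that $\varepsilon\phi=v\otimes v$.
\end{lem}

\begin{proof}
Choose an isomorphism $V^*\cong V$. The map $V\to V^*$ adjoint to $v\otimes v$
sends the head of $V$ onto the socle, so it is a scalar multiple of
multiplication by $t^h$. As $t^{2h+1}=0$, this multiplication factors as
$V\xrightarrow{t^h}\Gamma\to V$. Therefore $v\otimes v$ factors through the
free module $\Gamma\otimes V$, and so it lifts through $\varepsilon$. Average
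a lift over the interchange of the factors.
\end{proof}

Fix $w\ge1$ and $n=2pw$. Divide the letters $1,\dots,n$ into $2w$ consecutive
blocks of size $p$, which are alternately said to be of the first and of the
second kind. For $GL(U)$, letters of the first kind index vectors and letters
of the second kind index covectors. The group $\Pi=\Sigma^w$ acts on the
letters and preserves each block. For a set $X$ of letters, let $R(X)$ be the
space of invariant multilinear forms in the arguments indexed by $X$.

Let $C$ be the part of weight $n$ of the Koszul complex of $R_K$ on the
variables $x_{ij}$. It is a complex of $K\Pi$-modules with
$H_d(C)=T_d(n;K)$. Explicitly,
$$
C_d=\bigoplus_\sigma R(X_\sigma)\cdot\sigma ,
$$
where $\sigma$ runs over the matchings with $d$ edges and $X_\sigma$ is the
set of unmatched letters. For $GL(U)$, only edges joining letters of different
kinds occur. The differential deletes an edge $\{i,j\}$, with the usual sign,
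and multiplies by $\langle i,j\rangle$. When the two letters are of different
kinds, we take $i$ to be the one of the first kind.

Choose $u',u''$ with $\langle u',u''\rangle=1$, taking $u'=u''$ for $O(U)$ and
$u''\in U^*$ for $GL(U)$. Define $\ev:R(X)\to K$ by substituting $u'$ for each
argument of the first kind and $u''$ for each argument of the second kind.
This map is multiplicative. We get a $\Pi$-equivariant chain map
\begin{equation}\label{toM}
C\longrightarrow M(n)\otimes K,\qquad f\cdot\sigma\longmapsto\ev(f)\,\sigma .
\end{equation}
For $Sp(U)$ this formula is to be used only when every edge of $\sigma$ joins
letters of different kinds, and the other terms are sent to zero. The result
is still a chain map, because $\langle u',u'\rangle=\langle u'',u''\rangle=0$.

Next we define a complex $B$ by placing a copy of $\Gamma$ on each edge:
$$
B_d=\bigoplus_\sigma\ K\sigma\otimes\bigotimes_{e\in\sigma}\Gamma .
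$$
Here $\sigma$ runs over all matchings with $d$ edges. The differential deletes
an edge, with the usual sign, and applies $\varepsilon$ to the corresponding
factor. The actions of $\BS_n$ and $\Gamma$ on $B$ commute. We have $B_0=K$,
while $B_d$ is free over $\Gamma$ for $d\ge1$.

Given a matching, apply $\phi$ to the pair of factors of $V^{\otimes n}$ on
each edge, and apply $v$ to the remaining factors. By Lemma \ref{null} this
defines an equivariant chain map $M(n)\otimes V^{\otimes n}\to B$. Composing
with \eqref{toM}, we obtain a chain map
\begin{equation}\label{toB}
C\otimes V^{\otimes n}\longrightarrow B
\end{equation}
which commutes with $\Pi$ and $\Gamma$, and equals $\ev\otimes v^{\otimes n}$
in degree zero.

\begin{lem}\label{split}
The map $R(2p)[V]\to K$ induced by $\ev\otimes v^{\otimes2p}$ is a split
surjection of $\Gamma$-modules.
\end{lem}

\begin{proof}
Let $f=\prod_{i=1}^p\langle i,p+i\rangle$, and let $z$ be the class of
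$f\otimes1^{\otimes2p}$ in $R(2p)[V]$. Its image in $K$ is $1$. The element
$tz$ is a sum of $2p$ terms, one for each position. The diagonal copy of
$\BS_p$ in $\Sigma$ fixes $f$ and is transitive on each block. So the $p$
terms belonging to one block are equal, and $tz=0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main1}.}
Put $D=w(p-1)$, and suppose that $H_d(C)=0$ for all $d\le D$. Let $P$ and $Z$
be as in Proposition \ref{short}. Let $E$ be a resolution of the trivial
module by finitely generated free $K\Pi$-modules.

Multiplication of invariants gives a $\Pi$-homomorphism
$R(2p)^{\otimes w}\to C_0$. Lift it to a chain map
$$
\alpha:P^{\otimes w}\longrightarrow E\otimes C_0\subseteq E\otimes C.
$$
The source consists of projective modules, and $E\otimes C$ has no homology in
degrees at most $D$. Hence the restriction of $\alpha$ to the subcomplex in
degrees at most $D$ is null-homotopic as a map to $E\otimes C$.

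Now tensor over $K\Pi$ with $V^{\otimes n}$. The source becomes
$P[V]^{\otimes w}$, and its subcomplex $Z^{\otimes w}$ lies in degrees at most
$D$. Using \eqref{toB}, we get a map of complexes of $\Gamma$-modules
$$
\beta:Z^{\otimes w}\longrightarrow(E\otimes B_0)_\Pi
$$
which becomes null-homotopic in $(E\otimes B)_\Pi$. Here the subscript denotes
coinvariants. Consider the degreewise split exact sequence
$$
0\to(E\otimes B_0)_\Pi\to(E\otimes B)_\Pi\to Q\to0 .
$$
Up to homotopy, $\beta$ factors through a shift of $Q$. Since $E$ is free over
$K\Pi$, each term of $Q$ is a finite direct sum of modules $B_d$ with $d\ge1$,
and so is free over $\Gamma$. As $Q$ is bounded below and $Z^{\otimes w}$ is
bounded, $\beta$ in fact factors through a bounded complex of free
$\Gamma$-modules.

Compose $\beta$ with the augmentation $(E\otimes B_0)_\Pi\to K$. By
construction, the composite is
$$
Z^{\otimes w}\longrightarrow R(2p)[V]^{\otimes w}\longrightarrow K .
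$$
The first map is a quasi-isomorphism by Proposition \ref{short}, and the
second is a split surjection by Lemma \ref{split}. So, in the derived category
of $\Gamma$, the identity of $K$ factors through a bounded complex of free
modules. This is impossible, because $\Ext^i_\Gamma(K,K)\ne0$ for all $i\ge0$.
The contradiction proves (a).

For (b), take $w=m^2p+1$. If $d\le w(p-1)$, then
$$
n-2d\ge2w>2m\sqrt{pw}=m\sqrt{2n},
$$
so $T_d(n;\Q)=0$ by Lemma \ref{rational}. The Koszul complex of $R$ is free
over $\Z$ and has finite rank in each multidegree. Part (a) and the universal
coefficient theorem now give (b). \hfill$\square$

\section{Restriction of the matching complex}

We turn to Theorem \ref{main2}, and abbreviate $H(n,s;K)$ to $H(n,s)$. Let
$1_j^+$ and $1_j^-$ be the trivial and the sign module of $\BS_j$. For $j<p$,
let $e_j^\pm\in K\BS_n$ be the corresponding idempotents of the copy of
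$\BS_j$ on the last $j$ letters. We put $e_j^\pm=0$ if $j>n$. For modules $L$
and $L'$ of $\BS_a$ and $\BS_b$, we write $L\circ L'$ for the
$\BS_{a+b}$-module induced from $L\boxtimes L'$.

The case $j=1$ of the next lemma goes back to Bouc \cite{Bo}. Related
sequences appear in \cite{Jo1}.

\begin{lem}\label{sequence}
Let $1\le j<p$ and $j\le n$. There is an exact sequence of
$K\BS_{n-j}$-modules
\begin{multline*}
H(n-2j,s-2)\circ1_j^\mp\longrightarrow H(n-2j+1,s-1)\circ1_{j-1}^\mp\\
\longrightarrow e_j^\pm H(n,s)\longrightarrow H(n-2j,s)\circ1_j^\mp .
\end{multline*}
\end{lem}

\begin{proof}
All complexes are taken over $K$. Filter $M(n)$ by the number $a$ of edges
which join one of the last $j$ letters to one of the others. The $a$th factor
is induced to $\BS_{n-j}\times\BS_j$ from the complex
$$
M(n-j-a)\boxtimes1_a^-\boxtimes M(j-a),
$$
with degrees raised by $a$. Here $\BS_a$ is embedded diagonally and permutes
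the $a$ joining edges. After applying $e_j^\pm$, this factor becomes
$$
\bigl(M(n-j-a)\circ1_a^\mp\bigr)\otimes e^\pm_{j-a}M(j-a),
$$
with the same shift.

We claim that $e_b^\pm M(b)$ is exact for $2\le b<p$. Every oriented matching
on $b$ letters is fixed by some transposition, so $e_b^-M(b)=0$. A matching
with at least two edges is negated by a permutation which interchanges two of
its edges. Hence $e_b^+M(b)$ is spanned by the empty matching and the sum of
all edges. The differential between them is $\binom b2$, which is nonzero in
$K$. This proves the claim.

For $b=0,1$ the complex is $K$ in degree zero. So only $a=j-1$ and $a=j$
contribute to homology, and the associated long exact sequence is the one
stated.
\end{proof}

\begin{lem}\label{box}
Let $1\le j\le h+1$, and let $D$ be a simple $K\BS_n$-module with
$e_j^+D=e_j^-D=0$. Then $D\cong S^\lam$ for a partition $\lam$ with fewer than
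$j$ rows and fewer than $j$ columns. In particular, $D$ is projective.
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being clear. A simple submodule of the
restriction of $D$ to $\BS_{n-1}$ satisfies the same hypothesis, so it is some
$S^\mu$ of the stated form. Then $D$ is a quotient of $S^\mu\circ1_1^+$. This
module has a filtration by the $S^\lam$, where $\lam$ is obtained from $\mu$
by adding a node. The hook lengths of such a $\lam$ are at most $2j-2<p$.
Hence these Specht modules are simple and projective, and $D$ is one of them.

The dimension of $e_j^\pm S^\lam$ is the same as in characteristic zero. So
$e_j^+S^\lam=0$ forces $\lam$ to have fewer than $j$ columns, and
$e_j^-S^\lam=0$ forces it to have fewer than $j$ rows.
\end{proof}

\begin{prop}\label{vanish}
If $H(n,s)\ne0$, then $n\ge N_p(s)$.
\end{prop}

\begin{proof}
We use induction on $n$, and may assume that $s\ge1$. Put $j=\min(s,h+1)$, so
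that $N_p(s)=N_p(s-1)+2j-1$.

Suppose that both $e_j^+$ and $e_j^-$ annihilate $H(n,s)$, and let $D$ be a
composition factor. By Lemma \ref{box}, $D$ is projective. It is therefore a
quotient of the chain module $M_d(n)\otimes K$, where $n-2d=s$. That module is
generated by a single matching, which is fixed by the symmetric group on its
$s\ge j$ unmatched letters. Hence $e_j^+D\ne0$, a contradiction.

Lemma \ref{sequence} now shows that $H(n-2j+1,s-1)\ne0$ or $H(n-2j,s)\ne0$. In
either case the induction hypothesis gives $n\ge N_p(s)$.
\end{proof}

The last lemma of this section holds over $\Z$. The identity \eqref{homotopy}
in its proof is a one-vertex form of the Laplacian calculation in \cite{DW}.

\begin{lem}\label{summand}
For $n\ge1$, the abelian group $H(n,s;\Z)$ is isomorphic to a direct summand
of $H(n+2,s;\Z)$.
\end{lem}

\begin{proof}
Put $a=n+1$ and $b=n+2$. For an oriented matching $\sigma$ on
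$\{1,\dots,n\}$, let $\tau(\sigma)=\sum_i\{i,a\}\wedge\sigma$, where $i\le n$
runs over the unmatched letters. Then
\begin{equation}\label{homotopy}
(\partial\tau+\tau\partial)(\sigma)=\sum_{i=1}^n(i,a)\sigma ,
\end{equation}
where $(i,a)$ is a transposition. Indeed, each unmatched letter contributes
$\sigma$. Each edge $\{i,k\}$ contributes the two matchings in which it is
replaced by $\{i,a\}$ or by $\{k,a\}$. All other terms cancel.

Define
$$
\Phi(\sigma)=\sum_{i=1}^n\{i,b\}\wedge(i,a)\sigma-\tau(\sigma).
$$
By \eqref{homotopy} we have $\partial\Phi=-\Phi\partial$. Define $\Psi$ on
$M(n+2)$ by $\Psi(\{1,b\}\wedge\rho)=(1,a)\rho$, and let it be zero on
matchings which do not contain $\{1,b\}$. Then $\partial\Psi=-\Psi\partial$,
and $\Psi\Phi$ is the identity of $M(n)$. Since $\Phi$ adds one edge and two
letters, it preserves $s$.
\end{proof}

\section{Tilting modules in the fundamental alcove}

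In this section $p\ge5$, so that $h+2<p$. We single out two families of simple
modules which survive the passage from $s$ to $s+1$ in Lemma \ref{sequence}.

\begin{dfn}
A simple $K\BS_n$-module $D$ is \emph{of type $+$} if
$e_{h+1}^+D=e_{h+2}^-D=0$. It is \emph{of type $-$} if
$e_{h+1}^-D=e_{h+2}^+D=0$.
\end{dfn}

The two types are interchanged by tensoring with the sign module. They belong
to the completely splittable modules of Kleshchev \cite{Kl} and Mathieu
\cite{Ma}. Lemma \ref{alcove} is essentially known from that theory, and we
prove it in the form that we need.

Let $\mathcal A_n=\End_{GL(V)}(V^{\otimes n})$. By \cite{DP} (see also
\cite{Har}), $\mathcal A_n$ is the quotient of $K\BS_n$ by the ideal generated
by $e_{h+2}^-$. The simple $\mathcal A_n$-modules $D$ correspond to the
isomorphism classes of indecomposable summands $T(D)$ of $V^{\otimes n}$,
which are tilting modules. For an idempotent $e\in\mathcal A_n$, we have
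$eD\ne0$ if and only if $T(D)$ is a summand of $eV^{\otimes n}$.

Recall that a homomorphism $f$ of finite-dimensional $GL(V)$-modules is
\emph{negligible} if $fg$ has trace zero for every homomorphism $g$ in the
opposite direction. We use the following facts from \cite{BC,EO}.
\begin{enumerate}
\item[(N1)] The negligible homomorphisms form a tensor ideal. The identity of
an indecomposable module is negligible if and only if $p$ divides its
dimension.
\item[(N2)] The quotient $\overline{\mathcal A}_n$ of $\mathcal A_n$ by its
negligible elements is semisimple. Its simple modules are those $D$ for which
$p\nmid\dim T(D)$.
\end{enumerate}

\begin{lem}\label{alcove}
A simple $\mathcal A_n$-module $D$ is of type $+$ if and only if
$p\nmid\dim T(D)$.
\end{lem}

\begin{proof}
The module $\Sym^{h+1}V$ is simple, and its dimension $\binom ph$ is divisible
by $p$. By (N1), the image of $e_{h+1}^+$ in $\mathcal A_n$ is negligible. So
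if $p\nmid\dim T(D)$, then $D$ is of type $+$.

Conversely, we show by induction on $n$ that if $D$ is of type $+$, then
$T(D)=\nabla(\mu)$ with $\mu_1-\mu_{h+1}\le h$. Weyl's formula then gives
$p\nmid\dim T(D)$. The case $n=0$ is clear.

Let $D_1$ be a composition factor of the restriction of $D$ to $\BS_{n-1}$. It
is of type $+$, so $T(D_1)=\nabla(\lam)$ with $\lam_1-\lam_{h+1}\le h$. Also
$T(D)$ is a summand of $\nabla(\lam)\otimes V$. The factors $\nabla(\mu)$ in a
good filtration of this tilting module satisfy $\mu_1-\mu_{h+1}\le h+1$. These
weights lie in the closure of the fundamental alcove, so each $\nabla(\mu)$ is
simple and tilting \cite[II.5.6]{Ja}. Hence $T(D)=\nabla(\mu)$ for one of
them.

Suppose that $\mu_1-\mu_{h+1}=h+1$. Write
$\nabla(\mu)=\nabla(\nu)\otimes\det^c$, where $\nu_1=h+1$ and $\nu_{h+1}=0$.
All hook lengths of $\nu$ are at most $2h$. So $S^\nu$ is simple and
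projective, with $T(S^\nu)=\nabla(\nu)$ and $e_{h+1}^+S^\nu\ne0$. Moreover
$\det=\bigwedge^{h+1}V$ is a summand of $V^{\otimes(h+1)}$. It follows that
$\nabla(\mu)$ is a summand of $e_{h+1}^+V^{\otimes n}$. This contradicts
$e_{h+1}^+D=0$.
\end{proof}

\begin{lem}\label{up}
If $D$ is of type $+$, then $D\circ1_h^+$ has a simple quotient of type $+$.
\end{lem}

\begin{proof}
Let $D$ be a module for $\BS_n$. The dimension $\binom{2h}h$ of $\Sym^hV$ is
prime to $p$. So $T(D)\otimes\Sym^hV$ has an indecomposable summand $T(D')$ of
dimension prime to $p$, and $D'$ is of type $+$ by Lemma \ref{alcove}. By the
choice of $D'$, the $\BS_n$-module $e_h^+D'$ has $D$ as a composition factor.

By (N1) and (N2), $\BS_n$ acts on $D'$ through the semisimple algebra
$\overline{\mathcal A}_n$. Thus $D$ is a submodule of $e_h^+D'$, and Frobenius
reciprocity gives a surjection $D\circ1_h^+\to D'$.
\end{proof}

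\begin{lem}\label{lift}
Let $L$ be a finite-dimensional $K\BS_n$-module with
$e_{h+2}^+L=e_{h+2}^-L=0$. Suppose that the $\BS_{n-h-1}$-module $e_{h+1}^-L$
has a simple quotient of type $+$. Then $L$ has a simple quotient of type $+$
or of type $-$.
\end{lem}

\begin{proof}
Put $e=e_{h+1}^-$, and regard $L$ as an $\mathcal A_n$-module. If
$L\ne\mathcal A_neL$, then $L$ has a simple quotient annihilated by $e$, and
this quotient is of type $-$. So assume that $L=\mathcal A_neL$.

Since $eV^{\otimes n}=V^{\otimes(n-h-1)}\otimes\det$, we have
$e\mathcal A_ne=\mathcal A_{n-h-1}$. Let $eL\to D'$ be a surjection onto a
simple module of type $+$. Let $L_0$ be the largest submodule of $L$ such that
$eL_0$ lies in its kernel, and put $D=L/L_0$. Then $eD=D'$. Every nonzero
submodule of $D$ contains $eD$, and $eD$ generates $D$. So $D$ is simple, and
$T(D)=T(D')\otimes\det$. By Lemma \ref{alcove}, $D$ is of type $+$.
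\end{proof}

\section{The second main result}

It remains to show that the bound in Proposition \ref{vanish} is attained.

\begin{prop}\label{extremal}
Let $p\ge5$ and $s\ge h$. Then $H(N_p(s),s)$ has a simple quotient of type $+$
or of type $-$.
\end{prop}

\begin{proof}
Write $n_s=N_p(s)$ and $H_s=H(n_s,s)$. Note that $n_{s+1}=n_s+p$ for $s\ge h$.
We use induction on $s$.

For $s=h$ we have $n_s=h^2$, and $H(h^2,h;\Q)=S_\Q^{(h^h)}$ by Lemma
\ref{bouc}. The partition $(h^h)$ is a $p$-core. So $S^{(h^h)}$ is a
projective composition factor of $H_h$, and hence a quotient. It is of type
$+$.

Suppose that $H_s$ has a simple quotient $D$ of one of the two types. Lemma
\ref{sequence} is symmetric in the two signs, and Lemmas \ref{up} and
\ref{lift} may be tensored with the sign module. We may therefore assume that
$D$ is of type $+$.

First apply Lemma \ref{sequence} to $H_{s+1}$ with $j=h+2$. The modules on
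either side of $e_j^\pm H_{s+1}$ are induced from $H(n_s-2,s)$ and
$H(n_s-3,s+1)$. Both vanish by Proposition \ref{vanish}. Hence
\begin{equation}\label{killed}
e_{h+2}^+H_{s+1}=e_{h+2}^-H_{s+1}=0 .
\end{equation}
Next take $j=h+1$. Since $H(n_s-1,s+1)=0$, we get an exact sequence
$$
H(n_s-1,s-1)\circ1_{h+1}^+\longrightarrow H_s\circ1_h^+\longrightarrow
e_{h+1}^-H_{s+1}\longrightarrow0 .
$$
By Lemma \ref{up}, the middle term has a simple quotient $D'$ of type $+$. The
first term is generated by vectors fixed by a copy of $\BS_{h+1}$, whereas
$e_{h+1}^+D'=0$. So the first term maps to zero in $D'$, and $D'$ is a quotient
of $e_{h+1}^-H_{s+1}$. In view of \eqref{killed}, Lemma \ref{lift} completes
the induction.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main2}.}
If $n<N_p(s)$, then $H(n,s;\F_p)=0$ by Proposition \ref{vanish}. By the
universal coefficient theorem, the finitely generated group $H(n,s;\Z)$ then
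has no element of order $p$. This proves the ``only if'' assertions in both
parts.

Let $s\ge h+2$ and $n_0=N_p(s)$. We claim that $H(n_0,s;\Z)$ has an element of
order $p$. For $p=3$ this is Lemma \ref{bouc}, part 2). Let $p\ge5$. By
Proposition \ref{extremal}, $H(n_0,s;\F_p)\ne0$. By Proposition \ref{vanish},
$H(n_0,s+2;\F_p)=0$, so the integral homology one degree lower has no
$p$-torsion. Hence
$$
H(n_0,s;\Z)\otimes\F_p=H(n_0,s;\F_p)\ne0 .
$$
On the other hand $s^2-n_0=(s-h)(s-h-1)>0$, so $H(n_0,s;\Z)$ is finite by
Lemma \ref{bouc}. This proves the claim.

By Lemma \ref{summand}, $H(n,s;\Z)$ has an element of order $p$ for every
$n\ge n_0$ with $n\equiv s\pmod2$. This proves (b), and it proves (a) for
$s\ge h+2$. Finally, if $s\le h+1$, then $N_p(s)=s^2$. For $n\ge s^2$ the
rational homology is nonzero by Lemma \ref{bouc}, and hence so is
$H(n,s;\F_p)$. \hfill$\square$

\end{document}
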